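\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
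\def\bq{\begin{quotation}}
\def\eq{\end{quotation}}

\begin{document}

\title{Stiffness of Centered Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study random walks on the homogeneous spaces $G/\Delta$, where $G$ is a
closed group of real matrices and $\Delta$ is a closed unimodular subgroup,
for instance a discrete one. Let $\mu$ be a probability measure on $G$ with a
finite first moment and no drift along the characters of the Zariski closure
of the group it generates. We show that every $\mu$-stationary probability
measure on $G/\Delta$ is invariant. The Zariski closure is otherwise
arbitrary. In particular, the conclusion holds for every symmetric $\mu$ with
a finite first moment.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Stationary Measures and Lyapunov Exponents}
{\let\thefootnote\relax\footnotetext{Key words: random walk, stationary
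measure, stiffness, homogeneous space, non-reductive group.
AMS-MSC: 22E40, 37A17, 60B15.}}

Let $G$ be a closed subgroup of $\GL(d,\R)$ and $\mu$ a probability measure
on $G$. Write $\Gamma$ for the closed subgroup generated by the support of
$\mu$, and $\bH$ for the Zariski closure of $\Gamma$. We always assume that
$\mu$ has a \emph{finite first moment}:
\[
\textstyle\int_G\log\max(\|g\|,\|g^{-1}\|)\dd\mu(g)<\infty .
\]

\begin{df}
A probability measure $\nu$ on a $G$-space $X$ is \emph{stationary} if
$\mu*\nu=\nu$, and \emph{invariant} if $g\nu=\nu$ for all $g\in\Gamma$. The
random walk on $X$ is \emph{stiff} if all its stationary probability measures
are invariant.
\end{df}

Stationary measures describe the long-term behavior of a walk that is
recurrent in law. Stiffness, a notion due to Furstenberg \cite{F98}, says that
these measures are already visible from the group $\Gamma$.

For algebraic actions, stationary measures are well understood. They were
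classified by Benoist and Quint \cite{BQproj} when $\bH$ is reductive. Benoist
and Bru\`ere \cite{BB} showed on the affine Grassmannians that, when $\bH$ is
not reductive, the answer depends on the signs of Lyapunov exponents. Aoun and
Sert \cite{AS} then treated all projective actions.

On the quotients of $G$ by discrete subgroups, the known results require
either a semisimple $\bH$ or an expansion hypothesis. Our aim is to prove
stiffness on these spaces with no condition on the structure of $\bH$. We keep
only the following condition on the Lyapunov exponents.

\begin{df}
The measure $\mu$ is \emph{centered} if $\int_G\log|\chi(g)|\dd\mu(g)=0$ for
every rational character $\chi$ of $\bH$. Equivalently, in every algebraic
representation of $\bH$, the Lyapunov exponents of $\mu$ add up to zero.
\end{df}

\subsection{Action on $G/\Delta$}

Here is our main result.

\begin{thm}\label{main}
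Let $G$ be a closed subgroup of $\GL(d,\R)$ and $\Delta$ a closed unimodular
subgroup of $G$. Let $\mu$ be a centered probability measure on $G$ with a
finite first moment. Then every $\mu$-stationary probability measure on
$G/\Delta$ is $\Gamma$-invariant.
\end{thm}

The main case is that of a discrete subgroup $\Delta$, which need not be a
lattice. The group $\bH$ may be disconnected, and may have a unipotent
radical, compact factors and a central torus.

Stiffness was proved for strongly irreducible walks on tori by Bourgain,
Furman, Lindenstrauss and Mozes \cite{BFLM}, under a proximality assumption,
and by Benoist and Quint \cite{BQ1}; see also \cite{HS}. Benoist and Quint
\cite{BQ1,BQ2} proved it on quotients by lattices, for compactly supported
$\mu$, when $\bH$ is connected and semisimple with no compact factor.

The closest earlier work is that of Eskin and Lindenstrauss \cite{EL}. They
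allow a finite first moment and any discrete subgroup, and they replace
semisimplicity by uniform expansion on an invariant complement of a subalgebra
on which $\Gamma$ acts through a compact group. In Theorem \ref{main}, the
subalgebra with zero exponents may have no invariant complement, and the
action on it may be unbounded.

These works also prove that the stationary measures are homogeneous in the
semisimple case. No such conclusion can hold here, since $\Gamma$ may be a
diagonal flow, and we make no claim about which invariant measures occur. Some
walks that are not centered are also known to be stiff \cite{SW,PSS}; we do
not recover these results.

The first corollary involves no Lyapunov exponents.

\begin{cor}\label{corsym}
Let $G$ and $\Delta$ be as in Theorem \ref{main}, and let $\mu$ have a finite
first moment. The walk on $G/\Delta$ is stiff in each of the following
cases.\\
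a) The measure $\mu$ is symmetric.\\
b) The group $\bH$ is perfect, or is generated by unipotent elements.
\end{cor}

\begin{proof}
In case a), the function $\log|\chi|$ is odd under $g\mapsto g^{-1}$. In case
b), it vanishes.
\end{proof}

\begin{cor}
Every centered, and in particular every symmetric, random walk with a finite
first moment by affine automorphisms of a torus or of a compact nilmanifold is
stiff.
\end{cor}

\begin{proof}
Write the space as $N/\Lambda$ with $N$ simply connected and nilpotent. Take
$G=\mathrm{Aut}(\Lambda)\ltimes N$, which is closed in the linear algebraic
group $\mathrm{Aut}(N)\ltimes N$, and
$\Delta=\mathrm{Aut}(\Lambda)\ltimes\Lambda$.
\end{proof}

The next corollary does not mention random walks.

\begin{cor}
Let $G$ and $\Delta$ be as in Theorem \ref{main}, and let $\Gamma'$ be any
subgroup of $G$. Every non-empty compact $\Gamma'$-invariant subset of
$G/\Delta$ carries a $\Gamma'$-invariant probability measure.
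\end{cor}

\begin{proof}
Choose a symmetric $\mu$ with a finite first moment whose atoms form a
countable dense subgroup of $\Gamma'$ and carry all its mass. The compact set
carries a stationary measure, and Corollary \ref{corsym} applies.
\end{proof}

\begin{cor}
In the setting of Theorem \ref{main}, for every $x\in G/\Delta$, all weak
limit points of the sequence $\frac1n\sum_{j=1}^n\mu^{*j}*\delta_x$ are
$\Gamma$-invariant. If $\Gamma$ preserves no probability measure on
$G/\Delta$, this sequence converges weakly to $0$, and the walk is nowhere
recurrent in law.
\end{cor}

\begin{proof}
These limit points are finite stationary measures.
\end{proof}

\subsection{The Role of the Hypotheses}

One cannot omit the unimodularity of $\Delta$. By \cite{BB}, a symmetric,
compactly supported, Zariski dense walk on the affine group of $\R^d$ has a
stationary measure on the space of $k$-dimensional affine subspaces when
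$d/2\leq k<d$. This measure is not invariant, since it projects onto the
Furstenberg measure of a Grassmannian.

Contracting affine recursions are the usual source of counterexamples to
stiffness. They show that, for free groups, centering is exactly the right
condition.

\begin{prop}
Assume that $\mu$ has finite support and that $\Gamma$ is discrete and free of
rank at least $2$. If $\mu$ is not centered, there are a real algebraic group
$G'\supset\bH(\R)$ and a discrete subgroup $\Lambda$ of $G'$ such that the walk
on $G'/\Lambda$ is not stiff.
\end{prop}

\begin{proof}
Choose a real character $\chi$ with $\int\log|\chi|\dd\mu<0$. Since $\Gamma$
is free of rank at least $2$, it has an affine action
$t\mapsto\chi(\gamma)t+b(\gamma)$ on $\R$ with no fixed point. This action
contracts on average, so it has a stationary measure. It has no invariant
probability measure, since a contraction preserves only a Dirac mass.

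Let $G'=\bH(\R)\ltimes_\chi\R$, with translations $\tau_t$, and let
$\Lambda=\{\tau_{-b(\gamma)}\gamma\mid\gamma\in\Gamma\}$. This is a discrete
subgroup, and the map $t\mapsto\tau_t\Lambda$ is injective and
$\Gamma$-equivariant.
\end{proof}

\subsection{Strategy of the Proof}

In Chapter \ref{chred}, we diagonalize the walk by means of Oseledets'
theorem, and we deduce Theorem \ref{main} from a statement about twisted
products (Theorem \ref{twisted}) which is suited to induction. The three
remaining chapters prove this statement.

In Chapter \ref{chdim}, we show that a stationary measure $\nu$ which is not
invariant has positive dimension transversally to the subalgebra with zero
exponents (Proposition \ref{dim}). This is a transverse form of the invariance
principle of Ledrappier \cite{Led}, Baxendale \cite{Bax}, and Avila and Viana
\cite{AV}.

In Chapter \ref{chdrift}, we deduce that the limit measures of $\nu$ have
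symmetries along a unipotent group (Proposition \ref{drift}). We follow the
exponential drift of Benoist and Quint \cite{BQ1,BQ2}: we take two nearby
points, modify their recent past, and watch them separate. As in
\cite{EM,EL}, entropy provides the nearby points. Two features of our argument
remove the algebraic hypotheses.
\begin{itemize}
\item The two points need only share a finite part of their past. We can
therefore use the dimension of $\nu$ itself, and we need no Margulis function
and no separate study of the case of zero fiber entropy.
\item We modify the past while conditioning on the whole diagonal part of the
random product, unipotent and compact components included. This costs a
sublinear amount of information, so it leaves the walk almost free at most
times. This idea, which comes from the entropy criterion for the Liouville
property \cite{KV}, replaces both the local limit theorem and the analysis of
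Jordan blocks.
\end{itemize}

In Chapter \ref{chinv}, we apply Ratner's theorem, as in \cite{BQ1,BQ2}, and
conclude by induction on the dimension. Appendix \ref{app} states the results
that we quote. We do not use any result of \cite{EL}.

\section{Reduction to Twisted Products}\label{chred}
\bq
This chapter contains the algebraic part of the argument. It is the only place
where the centering of $\mu$ is used directly.
\eq

\subsection{Lyapunov Frames}

Let $H=\Gamma\,\bH(\R)^\circ$, an open subgroup of $\bH(\R)$. Let $H_0$ be the
subgroup generated by the one-parameter subgroups of $H$ that are unipotent or
diagonalizable over $\R$. By the Levi decomposition, $H_0$ is the identity
component of a normal real algebraic subgroup, $H/H_0$ is compact, and the
image of $\Gamma$ in $H/H_0$ is dense. We denote the Lie algebras by $\h$ and
$\h_0$. A representation of $H_0$ is \emph{algebraic} if it extends to a
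rational representation of its Zariski closure.

Let $\Omega=H^{\Z}$ and $\beta=\mu^{\otimes\Z}$, and let
$(T\om)_i=\om_{i+1}$. The \emph{past} of $\om$ is $\om^-=(\om_i)_{i<0}$, and
its \emph{future} is $(\om_i)_{i\geq0}$. We set
\[
g_n=g_n(\om)=\om_{-1}\cdots\om_{-n}.
\]
Given $\xi\in\h_0$ diagonalizable over $\R$, let $M$ be its centralizer in
$H$. Let $\nn^+$ and $\nn^-$ be the sums of the eigenspaces of
$\mathrm{ad}\,\xi$ in $\h$ with positive and with negative eigenvalues. Set
$N^\pm=\exp\nn^\pm\subset H_0$ and $Q^\pm=M\ltimes N^\pm$.

\begin{prop}\label{frames}
There exist such an element $\xi$ and a Borel map $\ph:\Omega\to H_0$ with the
following properties, on a $T$-invariant conull set.\\
a) One has $H=MH_0$.\\
b) The element $c_n=c_n(\om):=\ph(\om)^{-1}g_n\,\ph(T^{-n}\om)$ lies in $M$.
Writing $c_n=e^{n\xi}a_n$, one has
$\frac1n\log\max(\|a_n\|,\|a_n^{-1}\|)\to0$ in probability.\\
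c) The coset $\ph(\om)Q^-$ depends only on the future, and
$\ph(\om)=\theta(\om^-)h(\om)$ with $\theta(\om^-)\in H_0$ and
$h(\om)\in N^+$.\\
d) Given the past, the law of $h(\om)$ gives no mass to the zero set of any
non-zero polynomial on $N^+$.\\
e) The trace of $\xi$ vanishes in every algebraic representation of $H_0$.
\end{prop}

It follows from b) and c) that $c_n(\om)$ depends only on the past. Note also
that
\begin{equation}\label{cocycle}
c_t(\om)=c_n(\om)\,c_{t-n}(T^{-n}\om)\qquad(n\leq t).
\end{equation}

\begin{proof}
Let $\xi(\om)$ be the endomorphism of $\R^d$ equal to $\lambda$ on the
Oseledets space $V_\lambda(\om)$ of Theorem \ref{ose}. By Chevalley's theorem,
$\bH$ is the stabilizer of a line in some tensor representation. This line is
contained in an Oseledets space, so it is preserved by $\xi(\om)$. Hence
$\xi(\om)\in\h$, and then $\xi(\om)\in\h_0$.

We have $\xi(T\om)=\Ad(\om_0)\xi(\om)$, and the adjoint orbits of $H$ are
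locally closed. By ergodicity, $\xi(\om)=\Ad(\ph_1(\om))\xi$ for a fixed $\xi$
and a Borel map $\ph_1:\Omega\to H$. The groups $Q^\pm$ are the stabilizers in
$H$ of the two filtrations of $\R^d$ defined by $\xi$. Hence $\ph_1Q^+$
depends only on the past, and $\ph_1Q^-$ only on the future.

a) The class of $\ph_1$ in $H/MH_0$ is a function of the past and also a
function of the future, so it is constant. By equivariance it is fixed by
$\Gamma$, hence by $H$.

b), c) Using a), choose $\theta(\om^-)\in H_0$ with $\theta Q^+=\ph_1Q^+$. Let
$h(\om)\in N^+$ be defined by $\theta hM=\ph_1M$, and set $\ph=\theta h$. The
estimate on $a_n$ is Theorem \ref{ose}, because the law of $\ph(T^{-n}\om)$
does not depend on $n$.

d) The law of $\ph Q^-$ on $H/Q^-$ is stationary for the image of $\mu$ under
inversion. By a), the space $H/Q^-$ is open in the real points of an
irreducible homogeneous variety of $\bH$. We use Furstenberg's argument. Among
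the irreducible subvarieties of positive mass and minimal dimension, those of
maximal mass form a finite non-empty family. By stationarity, this family is
invariant under $\Gamma$, hence under $\bH$. Thus proper subvarieties have no
mass. It remains to note that $\theta(\om^-)h(\om)Q^-$ is independent of the
past.

e) A trace vanishes on commutators and on nilpotent elements. On $\h_0$, it is
therefore a linear combination of differentials of real characters $\chi$ of
the Zariski identity component $\bH^\circ$. Let $V$ be the representation of
$\bH$ induced from such a $\chi$. By a), every component of $\bH$ meets $M$,
so that
\[
[\bH:\bH^\circ]\,\mathrm{d}\chi(\xi)=\tr(\xi|_V)
=\textstyle\int\log|\det(g|_V)|\dd\mu(g)=0 .\qedhere
\]
\end{proof}

\subsection{Twisted Products}

Let $K$ be a maximal compact subgroup of $M$. The group $M$ is generated by
$K$ and by one-parameter subgroups contained in $H_0$, so $H=KH_0$. Thus the
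product map $H_0\rtimes K\to H$ is onto, with compact kernel.

We lift $\mu$ to the measure on $H_0\rtimes K$ that is invariant under this
kernel. The lift has a finite first moment. It generates the preimage of
$\Gamma$, which is Zariski dense and has dense image in $K$. Proposition
\ref{frames} remains true with the same $\xi$ and $\ph$. \emph{From now on we
assume that $H=H_0\rtimes K$, where $K$ centralizes $\xi$.}

\begin{df}
Let $X$ be an $H_0$-space. The \emph{twisted product} is the space $K\times X$
with the action of $H$ given by
\[
k_1h\cdot(k,x)=(k_1k,\,(k^{-1}hk)x)\qquad(k_1,k\in K,\ h\in H_0).
\]
Its \emph{fibers} are the sets $\{k\}\times X$.
\end{df}

\begin{thm}\label{twisted}
Let $G$ be a second countable Lie group with Lie algebra $\g$, and $\Delta$ a
closed unimodular subgroup. Let $\pi:H_0\to G$ be a continuous morphism such
that $\Ad\circ\pi$ is algebraic. Then every stationary probability measure on
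the twisted product $Y=K\times G/\Delta$ is invariant.
\end{thm}

\begin{proof}[Proof of Theorem \ref{twisted} $\Longrightarrow$ Theorem \ref{main}]
We may take $G=\GL(d,\R)$. Let $\nu$ be stationary on $G/\Delta$. The product
of the Haar measure of $K$ with $\nu$ is stationary for the diagonal action of
$H$ on $K\times G/\Delta$. The map $(k,x)\mapsto(k,k^{-1}x)$ turns this action
into the twisted product. Hence the product measure is invariant, and so is
$\nu$.
\end{proof}

We keep the notation of Theorem \ref{twisted} until the end of Chapter
\ref{chinv}. The group $G$ acts on the fibers of $Y$ by translations. The
group $H$ acts on the twisted product $K\times\g$, by Lie algebra isomorphisms
between the fibers. We write this action as $v\mapsto g\cdot v$ and leave out
the point of $K$. For $g\in H$, $y\in Y$ and $v$ in the corresponding fiber,
\begin{equation}\label{equiv}
g(\exp(v)\,y)=\exp(g\cdot v)\,gy .
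\end{equation}
Since $K$ is compact, all estimates on this linear action will be uniform over
the fibers. By the maximum principle, a stationary measure on $Y$ projects
onto the Haar measure of $K$.

\subsection{Linear Actions}

Since $K$ centralizes $\xi$ and normalizes $N^+$, the following objects are
the same in all fibers of $K\times\g$. Let $\g=\g_{<0}\oplus\g_0\oplus\g_{>0}$
be the decomposition according to the sign of the eigenvalues of $\xi$, and
let $\Pi_0$ and $\Pi_+$ be the projections onto $\g_0$ and $\g_{>0}$. Let
\[
\z:=\text{the largest $H_0$-invariant subspace of }\g_0,
\qquad E:=\g^{N^+}\cap\g_{>0}.
\]
Both are subalgebras. The space $E$ is $M$-invariant and consists of
ad-nilpotent elements.

We fix a Euclidean norm $|\cdot|$ on $\g$ and a $K$-invariant Euclidean norm
on $\h_0$. Let $B^+\subset N^+$ be the exponential of the unit ball of
$\nn^+$.

\begin{lem}\label{fixed}
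One has $\g^{N^+}=\z\oplus E$. There is a constant $C$ such that, for all
$w\in\g$,
\[
d(w,\z)\leq C\sup_{h\in B^+}|\Pi_+(h\cdot w)| .
\]
\end{lem}

\begin{proof}
In an algebraic representation of $H_0$, consider an $N^+$-fixed eigenvector
of $\xi$ with eigenvalue $\leq0$. In the submodule it generates, all
eigenvalues of $\xi$ are $\leq0$. By Proposition \ref{frames}.e, they all
vanish. Applied to $\g$, this proves the first claim.

Since $\xi$ is diagonalizable, it acts non-trivially on every non-zero
submodule of $\g/\z$. Hence all the eigenvalues of $\xi$ on $(\g/\z)^{N^+}$
are positive. If $w\notin\z$, the span of $N^+w$ in $\g/\z$ contains a
non-zero $N^+$-fixed vector, so $\Pi_+$ does not vanish on $N^+w$. As $B^+$ is
Zariski dense in $N^+$, the supremum is a seminorm whose kernel is contained
in $\z$.
\end{proof}

The next lemma is a variant of a result of Bougerol \cite{Bou}.

\begin{lem}\label{vector}
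Let $V$ be an algebraic representation of $H_0$. Every stationary probability
measure on the twisted product $K\times V$ is carried by $K\times V^{H_0}$.
\end{lem}

\begin{proof}
The $H$-translates of the functions $(k,v)\mapsto\ell(v)$, for $\ell\in V^*$,
have the form $\ell((k^{-1}hk)v)$. They span a finite-dimensional algebraic
representation of $H$. Evaluation maps $K\times V$ equivariantly into its
dual, and is injective on each fiber. It is thus enough to treat a stationary
measure $\lambda$ on an algebraic representation $V'$ of $H$. We may assume
that the support of $\lambda$ spans $V'$.

Almost surely, $g_n\lambda$ converges to a probability measure (Proposition
\ref{limit}). Hence the sequence $g_n$ is bounded in $\mathrm{End}(V')$.
Indeed, otherwise $g_n/\|g_n\|$ would have a non-zero limit along a
subsequence with $\|g_n\|\to\infty$, and the mass of $\lambda$ outside the
kernel of this limit would escape to infinity.

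The real random walk $\log|\det g_n|$ has mean $\tr(\xi|_{V'})=0$ and is
bounded above, so it vanishes. Therefore the products $g_n^{-1}g_{n+j}$ are
almost surely bounded, and $\Gamma$ acts on $V'$ through a compact group. The
same then holds for $H$, and $H_0$ acts trivially.
\end{proof}

\section{Transverse Dimension When $\nu$ Is Not Invariant}\label{chdim}
\bq
In this chapter and the next one, the subgroup $\Delta$ is discrete. We show
that a lack of invariance forces $\nu$ to give little mass to thin
neighborhoods of the direction $\z$.
\eq

\subsection{Mass Transport}

Let $X=G/\Delta$ and $D=\dim\g$. For a finite measure $\lambda$ on $X$ and
$x\in X$, define a Radon measure $\lambda^x$ on $G$ by
\[
\textstyle\lambda^x(A)=\int_X\#\{g\in A\mid gx=x'\}\dd\lambda(x').
\]
One has $\lambda^{gx}(A)=\lambda^x(Ag)$. For a bounded open neighborhood $\cB$
of $0$ in $\g$, we set $\lambda^x[\cB]=\lambda^x(\exp\cB)$. This number is
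finite, and it is positive for $\lambda$-almost every $x$.

For a measure $\nu$ on $Y$ projecting onto the Haar measure of $K$, we define
$\nu^y$ from the conditional measure of $\nu$ on the fiber of $y$. By
\eqref{equiv},
\begin{equation}\label{equiv2}
(g\nu)^{gy}[g\cdot\cB]=\nu^y[\cB].
\end{equation}

A \emph{gauge} is the open unit ball of a norm on $\g$ that satisfies
$\|[v,v']\|\leq\frac1{10}\|v\|\,\|v'\|$. The image of a gauge under an
automorphism is a gauge.

\begin{lem}\label{transport}
Let $\cB$ be a gauge, let $0<\tau\leq1$, and let $\cB'\supset\tau\cB$ be
bounded and open. For all finite measures $\lambda,\lambda'$ on $X$ and all
Borel functions $f\geq0$,
\[
\int_X\frac1{\lambda'^{\,x}[\cB']}\int_{\exp\cB}f(gx)\dd\lambda^x(g)
\dd\lambda'(x)\;\leq\;C\tau^{-D}\int_Xf\dd\lambda ,
\]
where $C$ depends only on $D$.
\end{lem}

\begin{proof}
Exchanging the roles of $x$ and $x'=gx$, we write the left-hand side as
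\[
\int_Xf(x')\int_{\exp\cB}\frac{\mathrm{d}\lambda'^{\,x'}(g)}
{\lambda'^{\,gx'}[\cB']}\dd\lambda(x').
\]
For $v,v'\in\cB$, the Campbell--Hausdorff series gives $e^ve^{-v'}=e^{v''}$
with $\|v''\|\leq C_0\|v-v'\|$, for a universal constant $C_0$. Hence
$\exp\cB$ is covered by at most $C\tau^{-D}$ Borel sets $A$ such that
$AA^{-1}\subset\exp\cB'$. For $g\in A$, one has
$\lambda'^{\,gx'}[\cB']\geq\lambda'^{\,x'}(A)$. Each set $A$ thus contributes
at most $1$ to the inner integral.
\end{proof}

We will apply this lemma in each fiber of $Y$.

\subsection{Using the Furstenberg Entropy}

For $r\geq s$, consider the boxes
\[
\cB_{r,s}=\{v\in\g\mid |v|<e^{-s},\ d(v,\z)<e^{-r}\}.
\]
Since $\z$ is a subalgebra, they are gauges as soon as $s$ is large enough.

\begin{prop}\label{dim}
Let $\nu$ be a stationary probability measure on $Y$ which is not invariant.
Then $\z\neq\g$, and there exist $s,\delta,p_0>0$ such that, for all large
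$r$,
\[
\nu(\{y\in Y\mid\nu^y[\cB_{r,s}]\leq e^{-\delta r}\})\geq p_0 .
\]
\end{prop}

\begin{proof}
Let $\KL$ denote the relative entropy. By assumption, the Furstenberg entropy
$\mathsf h=\int\KL(g\nu\,\|\,\nu)\dd\mu(g)$ lies in $(0,\infty]$. By the chain
rule, the entropy of $\mu^{*q}$ is $q\mathsf h$. Set
\[
\Psi_r(y)=\log\frac{\nu^y[\cB_{s,s}]}{\nu^y[\cB_{r,s}]}\geq0,
\qquad\psi(r)=\int_Y\Psi_r\dd\nu .
\]
Lemma \ref{transport} gives $\int e^{\Psi_r}\dd\nu\leq Ce^{D(r-s)}$. We will
show that $\psi$ grows linearly.

Let $\ell_1(g)$ and $\ell_0(g)$ be the positive parts of the logarithms of the
norms of $g^{-1}$ on $K\times\g$ and on $K\times\z$. Fix an integer
$C_1>\int\ell_1\dd\mu$. Let $g$ have law $\mu^{*q}$, and set
$\ell=\ell_0(g)+(\ell_1(g)-C_1q)^+$. By Proposition \ref{frames}.b,
$\ell_0(g)/q$ tends to $0$ in probability. By subadditivity, $\ell_1(g)$ is
bounded by a sum of $q$ independent integrable variables with the same law.
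Hence $\E\,\ell=o(q)$.

Let $y$ have law $\nu$ and be independent of $g$. For integers $s$ and
$r\geq s+C_1q$, write $r'=r-C_1q$, $\cB=\cB_{r,s}$ and $\cB'=\cB_{r',s}$, and
set
\[
A=\log\frac{(g\nu)^{gy}[\cB]}{\nu^{gy}[\cB]},\qquad
A'=\log\frac{\nu^y[g^{-1}\cdot\cB]}{\nu^y[\cB']} .
\]
In what follows, $C$ does not depend on $q$, $r$ or $s$.

\medskip\noindent\textbf{Upper bound for $A'$.}
By decomposing a vector along $\z$ and $\z^\perp$, we see that
$g^{-1}\cdot\cB\subset2e^{\ell}\cB'$. Lemma \ref{transport} gives
$\E(e^{A'}\mid g)\leq Ce^{D\ell}$. Hence $\E(A'^+)\leq C+o(q)$.

\medskip\noindent\textbf{Lower bound for $A$.}
Lemma \ref{transport}, with $\lambda$ and $\lambda'$ the fiber measures of
$\nu$ and $g\nu$, gives $\E(e^{-A}\mid g)\leq C$. More generally, for
$f\in C_c(Y)$, it gives
\[
\textstyle\E(e^{f(gy)-A}\mid g)\leq Ce^{o(1)}\int e^f\dd\nu ,
\]
where $o(1)$ is the oscillation of $f$ at scale $e^{-s}$. We apply Jensen's
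inequality and the formula
$\KL(\nu'\|\nu)=\sup_f(\int f\dd\nu'-\log\int e^f\dd\nu)$, and get
\[
\liminf_{s\to\infty}\ \inf_r\ \E(A\mid g)\geq\KL(g\nu\,\|\,\nu)-\log C .
\]
By Fatou's lemma, for each $q$ there is an $s$ such that
$\E A\geq q\min(\mathsf h,1)-C$ for all $r$.

\medskip\noindent\textbf{Conclusion.}
Let $F(y)=\log\nu^y[\cB]$. By \eqref{equiv2},
\[
A-A'=\Psi_r(y)-\Psi_{r'}(y)+F(y)-F(gy).
\]
The negative part of $F(y)-F(gy)$ is therefore integrable. Since $F(y)$ and
$F(gy)$ have the same law, a truncation shows that this difference is
integrable with mean $0$. Choosing first $q$ and then $s$ large, we obtain
\[
\psi(r)-\psi(r-C_1q)\geq q\min(\mathsf h,1)-C-o(q)\geq1 .
\]
If $\z=\g$, then $\psi=0$, which is a contradiction.

Since $\psi$ is non-decreasing, $\liminf\psi(r)/r\geq4\delta:=1/(C_1q)$. The
functions $\Psi_r/r$ are uniformly integrable, so the sets
$\{\Psi_r\geq2\delta r\}$ have measure bounded below for large $r$. This
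proves the proposition, because $\nu^y[\cB_{s,s}]$ is finite and does not
depend on $r$.
\end{proof}

\section{The Drift}\label{chdrift}
\bq
We now turn the estimate of Proposition \ref{dim} into a symmetry of the limit
measures (Proposition \ref{drift}).
\eq

\subsection{The Leafwise Measures}

Let $\nu$ be an ergodic stationary probability measure on $Y$ which is not
invariant. Let $\nu_\om$ be its limit measures, and let
$m=\int\delta_\om\otimes\nu_\om\dd\beta(\om)$. The map
$T(\om,y)=(T\om,\om_0y)$ preserves $m$ and is ergodic (Proposition
\ref{limit}).

Let $W$ be the simply connected nilpotent group with Lie algebra $E$. It acts
on $\Omega\times Y$, with discrete stabilizers, by
\[
\exp(e)\star(\om,y)=(\om,\ \exp(\ph(\om)\cdot e)\,y)\qquad(e\in E).
\]
Let $\sigma(z)$ be the leafwise measures of $m$ for this action (Proposition
\ref{leaf}). We normalize them by $\int f_0\dd\sigma(z)=1$, for a fixed
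function $f_0\geq0$ in $C_c(W)$ that is positive at the identity. They take
their values in a Polish space, for the vague topology.

Since $N^+$ fixes $E$, the vector $\ph(\om)\cdot e$ depends only on the past.
So does $\nu_\om$. Hence $\sigma(\om,y)$ depends only on $(\om^-,y)$. By
\eqref{equiv} and the uniqueness of leafwise measures, for almost every
$z=(\om,y)$,
\begin{equation}\label{sigmaeq}
\sigma(z)\propto c_n(\om)\cdot\sigma(T^{-n}z),
\end{equation}
where $M$ acts on $W$ through its action on $K\times E$. Let $W_z$ be the
closed subgroup of those $w\in W$ whose right translation multiplies
$\sigma(z)$ by a scalar.

\begin{prop}\label{drift}
For $m$-almost every $z$, the group $W_z$ is not trivial.
\end{prop}

The proof occupies the rest of this chapter. The random variables below depend
on an integer $t\to\infty$. Limits and symbols $o(\cdot)$ are meant \emph{in
probability}, and $\Theta$ denotes tight families of positive random
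variables. We will often use the following consequence of Lusin's theorem.

\medskip\noindent
(L) \emph{Suppose that two random points of a Polish space have laws bounded
by a fixed finite measure, and that their distance tends to $0$. Then so does
the distance between their images under any Borel map to a Polish space.}

\subsection{Choosing a Nearby Point}

Let $B(\om)$ be the unit ball of the subspace $\Ad(\ph(\om))\nn^+$ of $\h_0$.
On each fiber of $K\times\g$, define the seminorms
\[
S_n(v)=\sup\{\,|g_n\exp(u)g_n^{-1}\cdot v-v|\ \mid\ u\in B(T^{-n}\om)\}.
\]
The vector inside the norm is a polynomial of bounded degree in $u$. The map
$\Ad(\om_{-n-1})$ sends $B(T^{-n-1}\om)$ into
$\|\Ad\om_{-n-1}\|\,B(T^{-n}\om)$. Hence
\begin{equation}\label{lip}
S_{n+1}\leq L_nS_n,\qquad L_n:=C(1+\|\Ad\om_{-n-1}\|)^C\geq1 .
\end{equation}
The variables $\log L_n$ are integrable and have the same law.

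Let $\kappa$ be the smallest positive eigenvalue of $\xi$ on $\g\oplus\h_0$.
It exists because $\z\neq\g$ and $\xi$ has trace zero. With $s,\delta,p_0$ as
in Proposition \ref{dim}, fix $\gamma=\kappa\min(1,\delta/(4D+4))$. Define the
\emph{tubes}
\[
\cT_n=\{v\in\g\mid |v|<e^{-\gamma t},\ S_n(v)<\varepsilon\}.
\]
Here $\varepsilon>0$ is fixed, and small enough for the tubes to be gauges
when $t$ is large. This is possible because
$S_n([v,v'])\leq C(|v|+S_n(v))(|v'|+S_n(v'))$.

For a polynomial map $P:N^+\to\g$, write $\|P\|=\sup_{B^+}|P|$.

\begin{lem}\label{tube}
Let $n=n(t)\leq t$ tend to infinity. For $v\in\cT_n$, set
\[
w=c_n^{-1}\ph(\om)^{-1}\cdot v,\qquad P_v(h)=c_nh\cdot w-c_n\cdot w
\quad(h\in N^+).
\]
Uniformly in $v$, the following hold.\\
a) One has $\Theta^{-1}S_n(v)\leq\|P_v\|\leq\Theta S_n(v)$.\\
b) One has $d(w,\z)\leq e^{-\kappa n+o(n)}$ and $|w|\leq e^{-\gamma n+o(n)}$.\\
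c) For any tight family of elements $h\in N^+$, the vectors $c_nh\cdot w$ are
tight, and their distance to $E$ tends to $0$.
\end{lem}

\begin{proof}
a) We have $g_n=\ph(\om)c_n\ph(T^{-n}\om)^{-1}$, and the two frames are tight.
The suprema of a polynomial of bounded degree over two comparable balls are
comparable.

b) By a), $\sup_{h\in B^+}|c_nh\cdot w|\leq\Theta$. The element $c_n$ commutes
with $\Pi_+$, and its inverse has norm at most $e^{-\kappa n+o(n)}$ on
$\g_{>0}$. Lemma \ref{fixed} gives $w=w_0+w_1$, with $w_0\in\z$ and
$|w_1|\leq e^{-\kappa n+o(n)}$. On $\g_0$, the elements $c_n^{\pm1}$ have norm
$e^{o(n)}$. Since $N^+$ fixes $w_0$, we get, for tight $h$,
\begin{equation}\label{pizero}
|\Pi_0(c_nh\cdot w)-c_n\cdot w_0|\leq e^{-\kappa n+o(n)} .
\end{equation}
When $h$ is the identity, $|c_n\cdot w|\leq\Theta e^{-\gamma t}$. Hence
$|c_n\cdot w_0|$ and $|w_0|$ are at most $e^{-\gamma n+o(n)}$.

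c) The polynomial $h\mapsto c_nh\cdot w$ has tight norm, which gives the
tightness. For $h_1\in B^+$, we have
\[
h_1c_nh\cdot w=c_n(c_n^{-1}h_1c_n)h\cdot w ,
\]
and $c_n^{-1}h_1c_n$ tends to the identity uniformly in $h_1$. Thus
$c_nh\cdot w$ is moved by $o(1)$ under $B^+$, and its distance to
$\g^{N^+}=\z\oplus E$ tends to $0$. By \eqref{pizero}, its projection onto
$\g_0$ also tends to $0$.
\end{proof}

Let $(\om,y_1)$ have law $\beta\otimes\nu$. We think of $y_1$ as a position at
time $-t$. Given $n<t$, we draw a vector $v\in\cT_n$ so that $\exp(v)$ is
distributed according to the normalized restriction of $(g_t\nu)^{g_ty_1}$ to
$\exp\cT_n$. We then define $y_2$ by
\[
g_ty_2=\exp(v)\,g_ty_1 .
\]
By Lemma \ref{transport}, with $\tau=1$,
\begin{equation}\label{dom}
\text{the law of $(\om,y_2)$ is bounded by }C\,\beta\otimes\nu .
\end{equation}

\begin{lem}\label{scales}
There exists $p>0$ such that, for all large $t$, at least $pt$ integers
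$n\in[pt,(1-p)t]$ satisfy $\Pb(v\notin\cT_{n+1})\geq p$.
\end{lem}

\begin{proof}
Write $\rho[\cB]=(g_t\nu)^{g_ty_1}[\cB]$ and
$R_n=\rho[\cT_n]/\rho[\cT_n\cap\cT_{n+1}]\geq1$. Then
\[
\Pb(v\notin\cT_{n+1})=\E(1-1/R_n),\qquad
\textstyle\sum_{n<t}\log R_n\geq\log\rho[\cT_0]-\log\rho[\cT_t].
\]

For large $t$, the tube $\cT_0$ is the ball of radius $e^{-\gamma t}$. A
compact subset of $G/\Delta$ is covered by $O(e^{D\gamma t})$ balls of radius
$e^{-\gamma t}/3$, and the point $g_ty_1$ has law $\nu$. Hence
$\rho[\cT_0]\geq e^{-(D+1)\gamma t}$ with probability tending to $1$.

By Lemma \ref{tube}.b with $n=t$, we have
$g_t^{-1}\cdot\cT_t\subset\cB_{\kappa t/2,\,s}$ with probability tending to
$1$. By \eqref{equiv2} and Proposition \ref{dim}, it follows that
$\rho[\cT_t]\leq e^{-\delta\kappa t/2}$ with probability at least $p_0-o(1)$.
Our choice of $\gamma$ then gives, for large $t$,
\[
\textstyle\sum_{n<t}\E\log R_n\geq p_0\delta\kappa t/8 .
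\]

By \eqref{lip} and Lemma \ref{transport}, $\E(R_n\mid\om)\leq CL_n^D$. The
variables $\log R_n$ are therefore uniformly integrable. For $A>1$, one has
\[
\log R_n\leq A(1-1/R_n)+\mathbf 1_{R_n>A}\log R_n .
\]
Taking $A$ large, we find that $\frac1t\sum_{n<t}\E(1-1/R_n)$ is bounded below
by a positive constant. Since each term is at most $1$, the lemma follows.
\end{proof}

\subsection{Modifying the Past}

By Proposition \ref{frames}.b, with probability tending to $1$, the element
$a_t=e^{-t\xi}c_t$ lies in a deterministic subset of $M$ on which the norms of
$a$ and $a^{-1}$ are $e^{o(t)}$. Divide this subset into $e^{o(t)}$ cells, in
such a way that $\|a'a^{-1}-1\|\leq1/t$ for $a,a'$ in the same cell. Its
complement forms one more cell. Let $\zeta$ be the cell of $a_t$. Its Shannon
entropy satisfies $\mathsf H(\zeta)=o(t)$.

Choose integers $j=j(t)\to\infty$ with $j=o(t)$ and $j\,\mathsf H(\zeta)=o(t)$.
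Let $\mathcal F_n$ be the $\sigma$-algebra generated by $(\om_i)_{i<-n}$, and
set
\[
I_n=\mathsf H(\zeta\mid\mathcal F_n)-\mathsf H(\zeta\mid\mathcal F_{n-j})
\geq0 .
\]
This is the mutual information, given $\mathcal F_n$, between $\zeta$ and the
block $(\om_{-n},\dots,\om_{-n+j-1})$. The sum telescopes:
\[
\textstyle\sum_{n=j}^tI_n\leq j\,\mathsf H(\zeta)=o(t).
\]
\emph{We can therefore fix $n=n(t)$ as in Lemma \ref{scales}, with $I_n\to0$.}

Given $(\om,y_1,v)$, draw $\om'$ according to the conditional law
$\beta(\,\cdot\mid\mathcal F_n,\zeta)$ at $\om$. The sequence $\om'$ has law
$\beta$, and it agrees with $\om$ before time $-n$. We mark with a prime the
quantities attached to $\om'$. Set
\[
u=\ph(T^{-n}\om')^{-1}\ph(T^{-n}\om).
\]
By Proposition \ref{frames}.c, this is a tight family of elements of $N^+$.
Since $e^{t\xi}$ is central in $M$, Equation \eqref{cocycle} and the choice of
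the cells give
\begin{equation}\label{samec}
c'_nc_n^{-1}=c'_tc_t^{-1}\longrightarrow1 .
\end{equation}

The points $g'_ty_1$ and $g'_ty_2$ differ by $\exp(g'_ng_n^{-1}\cdot v)$. With
$w$ as in Lemma \ref{tube}, this reads
\begin{equation}\label{disp}
g'_ty_2=\exp(\ph(\om')\cdot e_t)\,g'_ty_1,\qquad
e_t:=(c'_nc_n^{-1})\,c_nu\cdot w .
\end{equation}

\begin{lem}\label{size}
The vectors $e_t$ are tight and $d(e_t,E)\to0$. There exists $\tau>0$ such
that $\Pb(|e_t|\geq\tau)\geq p/2$ for all large $t$.
\end{lem}

\begin{proof}
The first two claims follow from \eqref{samec} and Lemma \ref{tube}.c.

Since $I_n\to0$, Pinsker's inequality shows that the conditional law of the
block $(\om'_{-n},\dots,\om'_{-n+j-1})$ is at total variation distance $o(1)$
from $\mu^{\otimes j}$. We can thus construct a sequence $\om''$ such that:
\begin{itemize}
\item it agrees with $\om$ before time $-n$;
\item its coordinates from time $-n$ on are independent with law $\mu$, and
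independent of $(\om,y_1,v)$;
\item it agrees with $\om'$ on this block with probability tending to $1$.
\end{itemize}
Let $u''=\ph(T^{-n}\om'')^{-1}\ph(T^{-n}\om)$. By (L), the distance between
$u$ and $u''$ tends to $0$.

By Proposition \ref{frames}.d, given $T^{-n}\om$, the law of $u''$ gives no
mass to the zero set of a non-zero polynomial. The polynomials $P$ of bounded
degree with $\|P\|=1$ form a compact set. Hence, almost surely,
\[
\sup_{\|P\|=1}\Pb(\,|P(u'')|\leq\tau'\mid T^{-n}\om)
\xrightarrow[\tau'\to0]{}0 ,
\]
and the law of this supremum does not depend on $t$. The polynomial $P_v$ is a
function of $(\om,y_1,v)$. Therefore, for $\tau'$ small and $t$ large, we have
$|P_v(u)|\geq\tau'\|P_v\|$ with probability at least $1-p/8$.

With probability at least $p$, we have $v\notin\cT_{n+1}$, that is,
$S_{n+1}(v)\geq\varepsilon$. By \eqref{lip} and Lemma \ref{tube}.a, this
implies $\|P_v\|\geq\varepsilon/\Theta$. Finally,
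$c_nu\cdot w=P_v(u)+c_n\cdot w$ and $c_n\cdot w\to0$.
\end{proof}

\subsection{Comparing the Four Points}

So far, $y_1$ is independent of the coordinates of $\om$ before time $-t$. We
now give each point its own remote past.

For $i=1,2$, given all the previous variables, draw a past according to the
conditional law under $m$ of $\om^-$ knowing $y=y_i$. Substitute it for the
coordinates of $\om$ and of $\om'$ before time $-t$. This gives two sequences
$\om^i$ and $\om'^i$. Set
\[
z_i=(\om^i,\ g_ty_i),\qquad z'_i=(\om'^i,\ g'_ty_i).
\]
The sequence $\om'$ has law $\beta$ and is independent of $(y_1,y_2)$ given
$\om$. Hence \eqref{dom} also holds for $(\om',y_2)$. Since $m$ is
$T$-invariant, \emph{the laws of these four points are bounded by $Cm$}.

\begin{lem}\label{compare}
The distance between $\sigma(z'_1)$ and $\sigma(z'_2)$ tends to $0$.
\end{lem}

\begin{proof}
The distance between $z_1$ and $z_2$ tends to $0$. By (L), so does the
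distance between $\sigma(z_1)$ and $\sigma(z_2)$. It remains to compare
$\sigma(z_i)$ with $\sigma(z'_i)$.

Fix $i$, and write $\tilde\om=\om^i$ and $\tilde\om'=\om'^i$. The points
$T^{-t}z_i$ and $T^{-t}z'_i$ have the same past and the same position $y_i$.
By \eqref{sigmaeq},
\[
\sigma(z'_i)\propto c_t(\tilde\om')c_t(\tilde\om)^{-1}\cdot\sigma(z_i).
\]
So we only have to prove that $c_t(\tilde\om')c_t(\tilde\om)^{-1}\to1$.

Let $F,F',\tilde F,\tilde F'$ be the values of $\ph\circ T^{-t}$ at
$\om,\om',\tilde\om,\tilde\om'$. These are tight. By Proposition
\ref{frames}.c,
\[
F'=Fh,\quad\tilde F'=\tilde F\tilde h,\quad\tilde F=Fq,\quad\tilde F'=F'q',
\]
with $h,\tilde h\in N^+$ and $q,q'\in Q^-$.

The sequences $\om$ and $\om'$ agree before time $-n$, so $h=c^{-1}u^{-1}c$
with $c=c_{t-n}(T^{-n}\om)$. Since $u$ is tight and $t-n\geq pt$, the element
$h$ is within $e^{-\kappa pt+o(t)}$ of the identity. The same argument applies
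to $\tilde h$. As $q'=h^{-1}q\tilde h$ and $q$ is tight, the element
$q'q^{-1}$ of $Q^-$ is also within $e^{-\kappa pt+o(t)}$ of the identity. The
norm of $\Ad c_t$ on the Lie algebra of $Q^-$ is $e^{o(t)}$, and therefore
$c_tq'q^{-1}c_t^{-1}\to1$.

By definition, $c_t(\tilde\om)=\ph(\tilde\om)^{-1}\ph(\om)\,c_t\,q$, and the
same holds with primes. Hence
\[
c_t(\tilde\om')c_t(\tilde\om)^{-1}=
\big[\ph(\tilde\om')^{-1}\ph(\om')\big]\,\big[c'_tc_t^{-1}\big]\,
\big[c_tq'q^{-1}c_t^{-1}\big]\,\big[\ph(\om)^{-1}\ph(\tilde\om)\big].
\]
The first and last factors tend to $1$ by (L), and the second one does by
\eqref{samec}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
By \eqref{sigmaeq}, the Borel set where $W_z$ is trivial is $T$-invariant.
Suppose that it is conull. Choose a compact subset $\mathcal K$ of it on which
$\sigma$ and $\ph$ are continuous, and which is contained in the set $Z_0$ of
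Proposition \ref{leaf}. We take $m(\mathcal K)$ so close to $1$ that $z'_1$
and $z'_2$ both lie in $\mathcal K$ with probability at least $1-p/4$.

By (L) and Lemmas \ref{size} and \ref{compare}, we can choose one outcome for
each large $t$ in such a way that:
\begin{itemize}
\item the points $z'_1$ and $z'_2$ lie in $\mathcal K$;
\item the vectors $e_t$ are bounded, $|e_t|\geq\tau$, and $d(e_t,E)\to0$;
\item the distances between $\ph(\om')$ and $\ph(\om'^1)$, and between
$\sigma(z'_1)$ and $\sigma(z'_2)$, tend to $0$.
\end{itemize}
Along a subsequence, $z'_1\to z$ and $z'_2\to z'$ in $\mathcal K$, and
$e_t\to e\in E\smallsetminus\{0\}$. The sequences $\om'^1$ and $\om'^2$ agree
from time $-t$ on, so $z$ and $z'$ have the same component in $\Omega$.
Passing to the limit in \eqref{disp}, we get $z'=\exp(e)\star z$.

Moreover $\sigma(z')=\sigma(z)$. By Proposition \ref{leaf}, $\exp(e)$ belongs
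to $W_z$. This is a contradiction, and ergodicity concludes the proof.
\end{proof}

\section{Invariance of the Stationary Measure}\label{chinv}
\bq
We write $\nu$ as an average of homogeneous measures of positive dimension,
and we prove Theorem \ref{twisted} by induction.
\eq

\subsection{Homogeneous Components}

We keep the assumptions of Chapter \ref{chdrift}, and we assume that $G$ is
connected. This section adapts the final steps of \cite{BQ1,BQ2}.

\begin{lem}\label{connected}
For $m$-almost every $z$, the identity component $W_z^\circ$ is not trivial,
and $\sigma(z)$ is right $W_z^\circ$-invariant.
\end{lem}

\begin{proof}
By \eqref{sigmaeq}, $W_z=c_n\cdot W_{T^{-n}z}$. The norm $\epsilon_n$ of
$c_n^{-1}$ on $E$ tends to $0$ in probability.

Let $f(z)$ be the infimum of $|\log w|$ over the non-trivial elements
$w\in W_z$. It is finite by Proposition \ref{drift}, and
$f(T^{-n}z)\leq\epsilon_nf(z)$. Since $T$ preserves $m$, we get $f=0$. Thus
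the closed group $W_z$ is not discrete.

The group $W_z^\circ$ multiplies $\sigma(z)$ by a character. Let $f'(z)$ be
the norm of its differential. Then $f'(z)\leq\epsilon_nf'(T^{-n}z)$, so
$f'=0$.
\end{proof}

\begin{prop}\label{components}
Let $\mathcal H$ be the space of probability measures on $G/\Delta$ that are
invariant and ergodic under some non-trivial connected $\Ad$-unipotent
subgroup. There is a stationary probability measure $\lambda$ on the twisted
product $K\times\mathcal H$ such that
$\nu=\int\delta_k\otimes\alpha\dd\lambda(k,\alpha)$.
\end{prop}

\begin{proof}
We first disintegrate $m$ with respect to the map
$z=(\om,k,x)\mapsto(\om,k,W_z^\circ)$, and we check that almost every
conditional measure is invariant under the corresponding group $W_z^\circ$.

Take a plaque $O\star z_0$ of a flow box, through a typical point $z_0$, and
let $U=W_{z_0}^\circ$. At a typical point $w\star z_0$ of this plaque, the
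group is $wUw^{-1}$, which depends only on the coset $wU$. We may therefore
cut the plaque along these cosets, and the resulting partition refines our
disintegration. Its atoms are pieces of orbits of the groups $W_z^\circ$. By
Lemma \ref{connected}, the conditional measures of $m$ on these atoms are
restrictions of Haar measures. The last statement of Proposition \ref{leaf}
gives the invariance.

The group $W_z^\circ$ acts on the fiber of $z$ through a non-trivial connected
$\Ad$-unipotent subgroup of $G$. By Theorem \ref{ratner}, the ergodic
components of the conditional measures are homogeneous. Let $\alpha_z$ be the
component of $z$. For almost every $z$, it is the homogeneous measure whose
support is the closure of the orbit of $x$ under this subgroup.

This description shows that the map $z\mapsto(k,\alpha_z)$ depends only on
$(\om^-,k,x)$, and that it intertwines $T$ with the action of $\om_0$. Since
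$\om_0$ is independent of $(\om^-,k,x)$, its law $\lambda$ is stationary. By
construction, $\nu$ is the average of the measures
$\delta_k\otimes\alpha_z$.
\end{proof}

\subsection{Proof of Theorem \ref{twisted}}

We argue by induction on $\dim G/\Delta$. By the ergodic decomposition, we may
assume that the stationary measure $\nu$ is ergodic.

\medskip\noindent\textbf{First step: reduction to a discrete subgroup.}
Let $V$ be the exterior power of $\g$ of degree $\dim\Delta$, and let
$v_\Delta\in V$ span the line defined by the Lie algebra of $\Delta$. Since
$\Delta$ is unimodular, it fixes $v_\Delta$ up to sign. We thus have an
equivariant map
\[
Y\longrightarrow K\times V/\{\pm1\}\quad;\quad
(k,g\Delta)\longmapsto(k,\pm\Ad(g)v_\Delta).
\]
We apply Lemma \ref{vector} to the symmetric lift of the image of $\nu$. It
shows that $\Ad(g)v_\Delta$ is almost surely fixed by $\pi(H_0)$. The second
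coordinate is then invariant along the walk. By ergodicity, it is almost
surely equal to a constant $\pm v_0$.

Let $G_1$ be the identity component of the stabilizer of $v_0$. It contains
$\pi(H_0)$. The measure $\nu$ is carried by countably many $H$-invariant sets
of the form $K\times G_1x_0$, hence by one of them.

The identity component $L$ of the stabilizer of $x_0$ has the Lie algebra
defined by $v_0$, so it is a normal subgroup of $G_1$. Therefore $G_1x_0$ is
the quotient of $G_1/L$ by a discrete subgroup. The Lie algebra of $G_1/L$ is
a subquotient of $\g$, so $H_0$ acts on it algebraically. Finally,
$\dim G_1/L\leq\dim G/\Delta$. We may thus assume that $G$ is connected and
$\Delta$ is discrete.

\medskip\noindent\textbf{Second step: lowering the dimension.}
Suppose that $\nu$ is not invariant. Then $\dim G>0$ by Proposition \ref{dim},
and Proposition \ref{components} applies.

By Theorem \ref{ratner}, the space $\mathcal H$ is a countable union of orbits
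$G/\Delta'$, where $\Delta'$ is the stabilizer of a homogeneous measure of
positive dimension. The group $\Delta'$ acts transitively on the support of
this measure, with discrete stabilizers. It therefore contains a lattice and
is unimodular. Moreover, $\dim G/\Delta'<\dim G$.

By the induction hypothesis, the restriction of $\lambda$ to each set
$K\times G/\Delta'$ is invariant. Hence $\lambda$ is invariant, and so is
$\nu$. This contradiction proves Theorem \ref{twisted}, and with it Theorem
\ref{main}.\qed

\appendix
\section{Tools from Ergodic Theory}\label{app}
\bq
We state here the four results on which the proof relies, with the notation of
Chapter \ref{chred}.
\eq

\subsection{Oseledets Spaces}

\begin{thm}[\cite{Ose}]\label{ose}
Let $\mu$ be a probability measure on $\GL(V)$ with a finite first moment. For
almost every $\om$, there is a measurable decomposition
$V=\bigoplus_\lambda V_\lambda(\om)$, indexed by the Lyapunov exponents, with
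$\om_0V_\lambda(\om)=V_\lambda(T\om)$. Uniformly over the unit vectors $v$ of
$V_\lambda(\om)$,
\[
\tfrac1n\log|\om_{n-1}\cdots\om_0v|\to\lambda,\qquad
\tfrac1n\log|g_n^{-1}v|\to-\lambda .
\]
The sum $\bigoplus_{\lambda'\geq\lambda}V_{\lambda'}(\om)$ depends only on the
past, and $\bigoplus_{\lambda'\leq\lambda}V_{\lambda'}(\om)$ only on the
future. These decompositions are compatible with tensor operations, and
$\sum_\lambda\lambda\dim V_\lambda=\int\log|\det g|\dd\mu(g)$.
\end{thm}

\subsection{Limit Measures}

\begin{prop}[Furstenberg; see {\cite[Chap. 2]{Livre}}]\label{limit}
Let $\nu$ be a stationary probability measure on a locally compact second
countable $H$-space. For almost every $\om$, the sequence $g_n\nu$ converges
to a probability measure $\nu_\om$. One has $\nu=\int\nu_\om\dd\beta(\om)$ and
$\om_0\nu_\om=\nu_{T\om}$. The measure
$\int\delta_\om\otimes\nu_\om\dd\beta(\om)$ is invariant under
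$(\om,y)\mapsto(T\om,\om_0y)$. It is ergodic when $\nu$ is \emph{ergodic},
that is, extremal among stationary probability measures.
\end{prop}

\subsection{Leafwise Measures}

Let a simply connected nilpotent Lie group $W$ act on a standard probability
space $(Z,m)$, in a Borel way and with discrete stabilizers. A \emph{flow box}
is the image of an injective map $O\times\Sigma\to Z$, $(w,z)\mapsto wz$,
where $O\subset W$ is open and bounded and $\Sigma\subset Z$ is Borel. Its
\emph{plaques} are the sets $Oz$, for $z\in\Sigma$. Countably many flow boxes
cover $Z$.

\begin{prop}[{\cite[\S4]{BQ1}; see also \cite[\S6]{EiL}}]\label{leaf}
There is a Borel map $\sigma$ from $Z$ to the Radon measures on $W$, unique up
to scalars and null sets, with the following property. In every flow box, the
conditional measure of $m$ on the plaque of $z$ is proportional to the image
under $w\mapsto wz$ of the restriction of $\sigma(z)$ to the corresponding
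translate of $O$.

There is a conull set $Z_0$ on which the support of $\sigma(z)$ contains the
identity, and such that $\sigma(z)$ is proportional to the right translate of
$\sigma(wz)$ by $w$ whenever $z,wz\in Z_0$.

The measure $m$ is $W$-invariant if and only if $\sigma(z)$ is almost surely a
Haar measure.
\end{prop}

\subsection{Unipotent Flows}

A probability measure on $G/\Delta$ is \emph{homogeneous} if its stabilizer in
$G$ acts transitively on its support. Such a measure is determined by its
support.

\begin{thm}[Ratner {\cite[Thms 1 and 1.1]{Rat}; see also \cite[Prop. 2.1]{DM}}]
\label{ratner}
Let $G$ be a connected Lie group and $\Delta$ a discrete subgroup. Every
probability measure on $G/\Delta$ that is invariant and ergodic under a
connected $\Ad$-unipotent subgroup is homogeneous. As this subgroup varies,
these measures form countably many $G$-orbits.
\end{thm}

\end{document}
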